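# Charge Gap of Chiral Kondo Chains at Arbitrarily Weak Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The half-filled spin-1/2 Kondo chain is studied without approximation, for a class of bands that includes the nearest-neighbor band and the chiral band with an arbitrarily long exponential cutoff on its hopping. It is proved that every sufficiently small exchange $J$, of either sign, opens a charge gap of order $|J|$, uniformly in the length of the chain. The thermodynamic gap is at most $9/10$ of its Néel mean-field value. For the chiral band without cutoff, only an upper bound, of order $J^2$, is obtained.

---

The half-filled Kondo lattice is the standard model of a Kondo insulator. For a chain with nearest-neighbor hopping, numerical work and field theory indicate that the Fermi sea is unstable against any exchange $J$ [1–4], with a charge gap close to $J/2$ at weak coupling [3]. Much less has been proved. The ground state is a unique singlet [5] and the charge gap is at least the spin gap [6], but neither fact makes a gap positive. An exact solution exists for infinite-range hopping [7]. General stability theorems need a gap to start from [8], and Grover's recent bound on the Mott gap of the Hubbard model [9] needs an interaction larger than the bandwidth. We know of no proof that weak Kondo exchange opens a gap in a dispersive band.

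Wang and Gruber [10] asked whether the instability survives for the chiral band $e_k=-tk$. They used the approximation of Carruzzo and Yu [11], which keeps two scattering processes and at zero field reduces the local moments to a static staggered field. They obtained a gap for every $J\neq0$, approximately $J^2/8\pi t$ at weak coupling, and left open its confirmation by other methods.

Here we keep all scattering processes and all spin fluctuations. We prove that arbitrarily weak exchange produces an insulator whenever the chiral hopping is damped at some finite range, however long. The ordinary Kondo chain is covered as well. We first show that an approximate density plateau forces an exact gap. We then establish such a plateau by computing the ground-state energy per site up to $o(J^2)$. The results are Eqs. (23) and (25). For the undamped band of Ref. [10] we prove the upper bound (27), but not that the gap is positive.

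The chain has an even number $L$ of sites. We take $c_{x+L}=-c_x$, so that the momenta are odd multiples of $\pi/L$, as in Ref. [10]. With $c_x$ the electron spinor and $\vec\tau_x$ the Pauli matrices of the local moment, $H=H_0+V$, where

$$H_0=\sum_{x=1}^L\sum_{n\ge1}t_n\,(i c_x^\dagger c_{x+n}+{\rm h.c.})=\sum_k e_k c_k^\dagger c_k,\qquad V=\frac J4\sum_x c_x^\dagger(\vec\sigma\cdot\vec\tau_x)c_x. \tag{1}$$

Let $\nu\ne0$ be any finite positive measure with compact support in $(-1,1)$. Our bands are

$$t_n=\int z^{n-1}d\nu(z),\qquad e_k=-u(k)\sin k,\qquad u(k)=\int\frac{2\,d\nu(z)}{1-2z\cos k+z^2}>0. \tag{2}$$

The Fermi speeds are $v_0=u(0)$ and $v_\pi=u(\pi)$, and we put $\alpha=\min(v_0,v_\pi)/(v_0+v_\pi)$. The choice $\nu=t\delta_0$ is gauge equivalent to the cosine band and has $\alpha=1/2$. The choice $d\nu=t\,dz$ on $[-\xi,0]$, with $0<\xi<1$, gives

$$t_n=t\frac{(-1)^{n-1}\xi^n}{n},\qquad e_k=-2t\arctan\frac{\xi\sin k}{1+\xi\cos k},\qquad \alpha=\frac{1-\xi}{2}. \tag{3}$$

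This band tends to $-tk$ as $\xi\to1$. Its electrons all move in one direction, except on the narrow return branch $\cos k<-\xi$.

Let $Q=N-L$, where $N$ is the electron number. Let $E_N$ be the lowest energy at fixed $N$, let $E(\mu)$ be the lowest eigenvalue of $H-\mu Q$, and put $E_g=E(0)$. The thermodynamic gap $\Delta$ is twice the supremum of those $\mu\ge0$ for which the ground states of $H-\mu Q$ have $Q/L\to0$. We choose units with $|e_k|\le1$. The letters $C,c$ denote positive constants that depend only on the band.

Our first claim holds for every $J$. *Suppose that, for some $\mu>0$ and $0<\epsilon\le1$,*

$$H-E_g\ge\mu Q-\epsilon L. \tag{4}$$

*Then*

$$H-E_g\ge\mu(1-C\eta)|Q|,\qquad \eta=(\epsilon/\mu^2)^{1/6}. \tag{5}$$

At strong coupling, for example, the on-site spectrum gives (4) with $\epsilon=1$, and with $\mu=3J/4$ for $J>0$ or $\mu=|J|/4$ for $J<0$. Equation (5) then recovers the expected insulator.

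The proof uses the pseudospin symmetry [12]. Put $\Psi_x=(c_{x\uparrow},c_{x\downarrow}^\dagger)^T$, $\vec Q_x=\Psi_x^\dagger\vec\sigma\Psi_x$ and $Q^a(f)=\sum_xf_xQ_x^a$. We omit the index $a=z$, so that $Q(1)=Q$. Every $\vec Q_x$ commutes with $V$, and $H_0$ keeps its form when $c$ is replaced by $\Psi$. Hence $H$ is invariant under global pseudospin rotations, and in particular under $Q\to-Q$.

We may assume that $\eta$ is small. Define

$$r=\lceil\epsilon^{-1/2}\rceil,\qquad \ell_0=\lceil r/\eta^2\rceil,\qquad\text{so that}\qquad 1/r\le\epsilon r,\qquad \epsilon\ell_0\le C\eta\mu .$$

If $L<\ell_0$, then (5) is immediate because $Q$ is an integer. For $L\ge\ell_0$ we shall show that (4) implies a better inequality of the same form. This takes three tools.

The first tool is a twist of the Lieb–Schultz–Mattis type [13]. Let $\theta$ be periodic, with $|\theta_{x+1}-\theta_x|\le C/r$. Conjugate (4) by $\exp[\pm iQ^y(\theta)/2]$ and average over the sign. Then $Q$ becomes $Q(\cos\theta)$, and each hopping term is multiplied by $\cos[(\theta_{x+n}-\theta_x)/2]$. Since $\sum n^2|t_n|<\infty$,

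$$H-E_g\ge\mu Q(\cos\theta)-C\epsilon L. \tag{6}$$

The second tool is the localization formula [14]. Let $Y_j=Q(f_j)$ for $j=1,\dots,M$, with $\sum_x(f_{j,x+1}-f_{j,x})^2\le C/r$. For a fixed Lipschitz function $\vartheta$ and $A\subset\{1,\dots,M\}$, put

$$K_A=\prod_{j\in A}\sin\vartheta(Y_j)\prod_{j\notin A}\cos\vartheta(Y_j).$$

These operators commute with $V$, and $\sum_AK_A^2=1$. In $\sum_AK_AHK_A$ a hop from $y$ to $x$ is multiplied by $\prod_j\cos[\vartheta(Y_j+f_{j,x}-f_{j,y})-\vartheta(Y_j)]$. This differs from 1 by at most $C\sum_j(f_{j,x}-f_{j,y})^2$, so

$$\sum_AK_AHK_A\le H+CM/r\le H+C\epsilon rM. \tag{7}$$

The third tool is reflection positivity, in the form developed in Refs. [15–17]. Cut the ring into two equal halves, and let $\bar x=L+1-x$ be the mirror image of $x\le L/2$. With four Majorana operators per site,

$$H_0=\frac i2\sum_{a=1}^4\sum_{x<y}h(y-x)\gamma^a_x\gamma^a_y,\qquad h(n)=\int\frac{z^{n-1}+z^{L-n-1}}{1+z^L}\,d\nu .$$

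The matrix that couples the halves is positive semidefinite:

$$h(\bar y-x)=\int\frac{z^{L/2-x}z^{L/2-y}+z^{x-1}z^{y-1}}{1+z^L}\,d\nu .$$

Represent states as matrices $W$ on the Hilbert space of the left half, whose fermion parity is $P$. Left operators act by left multiplication, while $\gamma_{\bar x}W=iPWP\gamma_x$ and $\vec\tau_{\bar x}W=-W\vec\tau_x$. The hopping and exchange of the right half then act as right multiplication by those of the left half, and $Q_{\bar x}W=-WQ_x$. For a potential $F$ and a normalized state with $PWP=\pm W$, the expectation of $H-\mu Q(F)$ is

$${\rm Tr}\,WW^\dagger H_1+{\rm Tr}\,W^\dagger WH_2\mp\sum_i{\rm Tr}\,W^\dagger\Gamma_iW\Gamma_i .$$

Here the $\Gamma_i$ are Hermitian, and $H_1,H_2$ are the half-chain Hamiltonians with potentials $F_x$ and $-F_{\bar x}$. Put $W_1=(WW^\dagger)^{1/2}$ and $W_2=(W^\dagger W)^{1/2}$. Both commute with $P$, and the singular value decomposition gives

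$$2|{\rm Tr}\,W^\dagger\Gamma W\Gamma|\le{\rm Tr}\,W_1\Gamma W_1\Gamma+{\rm Tr}\,W_2\Gamma W_2\Gamma .$$

Using $W_1$ and $W_2$ as trial states, we find that the binding energy $\mathcal B(F)=E_g-\min{\rm spec}\,[H-\mu Q(F)]$ obeys

$$\mathcal B(F)\le\tfrac12[\mathcal B(F^+)+\mathcal B(F^-)], \tag{8}$$

where $F^\pm$ are the odd extensions of the two halves of $F$. By translation invariance, any pair of opposite bonds can serve as the cut.

Fix $\ell$ with $\ell_0\le\ell\le2\ell_0$. A *well* is a translate of

$$f_x=\sin\Big[\frac\pi2\min\Big(1,\frac xr,\frac{\ell+1-x}{r}\Big)\Big],\qquad 1\le x\le\ell,$$

extended by zero. Its first $r$ sites and its last $r$ sites are its two *ramps*. We claim that any sum $F$ of $M$ disjoint wells, with arbitrary signs, satisfies

$$H-E_g\ge\mu Q(F)-C\eta\mu M. \tag{9}$$

Unlike the error in (6), this error does not grow with $L$.

To prove (9), let $\beta$ be the maximum of $\mathcal B(F)/M$ over all such sums with $M\ge1$. Among the maximizers take those with the largest $M$, and among these take one whose longest run of uncovered sites is as long as possible. If a cut splits no well, (8) shows that each nonzero $F^\pm$ is again a maximizer. Since $M^++M^-=2M$, both then contain exactly $M$ wells.

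Suppose that the longest run is $1,\dots,z$, with $z>2\ell$. The bonds opposite to $(y,y+1)$, for $z-\ell<y\le z$, cannot all lie inside wells, because a well has only $\ell-1$ internal bonds. So one of these cuts splits no well. The half ending at $y$ contains a well, and hence contains all of $1,\dots,y$. Its reflection has an uncovered run of length at least $2y>z$, a contradiction. Thus $z\le2\ell$ and $L\le3\ell M$. Now (6) gives $\beta\le C\epsilon\ell\le C\eta\mu$, which is (9).

We next show that slowly varying charges are small in a state of low energy. Let $\psi$ be a translation eigenstate with $\langle H\rangle=E_g+\mathcal EL$. Call $g$ a *bump* if it is supported on at most $3r$ consecutive sites and $|g_{x+1}-g_x|\le C/r$. With $\Phi(y)=y\tanh y$, every bump and every axis $a$ satisfy

$$\langle\Phi(Q^a(g))\rangle\le Cr(\mathcal E+\epsilon)/\mu. \tag{10}$$

By rotating $\psi$ we may take $a=z$. Since $\Phi(sy)\le s^2\Phi(y)$ for $s\ge1$, we may also take $|g|\le1/2$. Place $M=\lfloor L/3r\rfloor$ disjoint translates $g_j$ on the ring and use (7) with $\vartheta(y)=\arctan e^y$. Bound the term $A$ from below by (6), with $\cos\theta=\sum_{j\in A}g_j-\sum_{j\notin A}g_j$. Because $\sin^2\vartheta-\cos^2\vartheta=\tanh y$, the result is $\mu M\langle\Phi(Q(g))\rangle\le(\mathcal E+C\epsilon)L$, which gives (10).

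The polarization of a ramp is $\Pi=\sum_{x\in\rm ramp}f_xQ_x$, and $e^{2\pi i\Pi}$ is a local version of Resta's operator [18]. Equation (10) pins $\Pi$ to the integers because SU(2) is simply connected. Indeed, the loop

$$s\mapsto e^{i\pi s\sigma^z}e^{i\pi s\,\hat n\cdot\vec\sigma},\qquad 0\le s\le1,$$

is trivial for $\hat n=-\hat z$ and equals $e^{2\pi is\sigma^z}$ for $\hat n=\hat z$. Moving $\hat n$ in small steps expresses the latter as a fixed finite product of loops close to the identity. Each of these has the form $e^{ig_1(s)\sigma^x}e^{ig_2(s)\sigma^y}e^{ig_3(s)\sigma^z}$, with smooth $g_i$ that vanish at $s=0,1$.

Setting $s=f_x$ on the ramp, we see that $e^{2\pi i\Pi}$ is a product of a fixed number of unitaries $e^{iQ^a(g)}$, each $g$ being a bump. For unitaries $\|(\prod U_i-1)\psi\|\le\sum\|(U_i-1)\psi\|$, and $|e^{iy}-1|^2\le C\Phi(y)$. Hence the signed distance $\delta\in[-1/2,1/2]$ of $\Pi$ from the nearest integer obeys

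$$\langle\delta^2\rangle\le Cr(\mathcal E+\epsilon)/\mu. \tag{11}$$

We can now count the charge. Take $M=\lfloor L/\ell_0\rfloor$ wells $f_j$ of length $\ell=\lfloor L/M\rfloor$, with at most one site between neighbors. Then $1-\sum_jf_j=\sum_jg_j$, where $g_j$ is a bump joining wells $j$ and $j+1$. Let $\delta_j,\delta_j'$ belong to the left and right ramps of well $j$. These operators are all diagonal in the occupation basis, and

$$Y_j=Q(f_j)=N_j+\delta_j+\delta'_j,\qquad Z_j=Q(g_j)=N_j'-\delta_j'-\delta_{j+1},$$

with integers $N_j,N_j'$. The fractional parts cancel in the sum, so $Q=\sum_j(N_j+N_j')$.

Choose $\vartheta=0$ for $y\le1/4$ and $\vartheta=\pi/2$ for $y\ge1/2$, linear in between. Then

$$\begin{aligned}N_j&\le(1+\eta)Y_j\sin^2\vartheta(Y_j)+C\eta^{-1}(\delta_j^2+\delta_j'^2),\\ N_j'&\le C[\Phi(Z_j)+\delta_j'^2+\delta_{j+1}^2].\end{aligned} \tag{12}$$

Only positive integers need checking. If $Y_j$ or $Z_j$ is below $1/2$, the corresponding integer is 1 and the two fractional parts add to more than $1/2$ in modulus. Otherwise use $|\delta_j+\delta_j'|\le\eta/2+(\delta_j+\delta_j')^2/2\eta$ in the first line and $N_j'\le3Z_j$ in the second.

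Apply (7) once more, and bound the term $A$ by (9) with $F=\sum_{j\in A}f_j$. This gives

$$\mu(1-C\eta)\sum_j\langle Y_j\sin^2\vartheta(Y_j)\rangle\le\mathcal EL+C\epsilon rM .$$

Combining this with (10)–(12) and $rM\le\eta^2L$, we obtain

$$\mu\langle Q\rangle\le(1+C\eta)\mathcal EL+C\eta\epsilon L. \tag{13}$$

Since $H$, $Q$ and the translation have a common eigenbasis, (4) holds again with $\mu/(1+C\eta)$ and $\epsilon/4$ in place of $\mu$ and $\epsilon$. Each repetition at least halves $\eta^6$, so the total relative loss in $\mu$ is at most $C\eta$. After finitely many steps $\ell_0$ exceeds $L$, and (5) follows.

It remains to verify (4) at weak coupling. Put $m=|J|/4$ and $\lambda=\ln(1/m)$. From now on $o(\cdot)$ refers to $J\to0$, uniformly in even $L\ge1/|J|$. Sums over $k$ are estimated from the fact that at most $CyL$ momenta have $|\sin k|\le y$. Define

$$d_k=\frac{|e_k|+|e_{k+\pi}|}2,\quad R_k=\sqrt{d_k^2+m^2},\quad \alpha_k=\frac{u(k)}{u(k)+u(k+\pi)},\quad \omega_k=2\alpha_kR_k .$$

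Then $\alpha_k+\alpha_{k+\pi}=1$ and $|e_k|=2\alpha_kd_k$, and $\omega_k$ is even and comparable to $m+|\sin k|$. We take

$$\mu=\tfrac12\inf_{k\in\mathbb R}\omega_k=(1-o(1))\,\alpha m, \tag{14}$$

and let $\psi$ be a ground state of $H-\mu Q$ that is also a translation eigenstate.

The lower bound on its energy comes from completing a square. Write

$$V=\sum_{kk'}c_k^\dagger V_{kk'}c_{k'},\qquad V_{kk'}=\frac J{4L}\sum_xe^{-i(k-k')x}\,\vec\sigma\cdot\vec\tau_x .$$

Let $\kappa_{kk'}\in\{0,1\}$ be symmetric, with $\kappa_{k,k+\pi}=1$, and let $V^\kappa$ retain the terms with $\kappa_{kk'}=1$. Introduce

$$\Sigma_{kk'}=\frac{2(e_k\delta_{kk'}+\kappa_{kk'}V_{kk'})}{\omega_k+\omega_{k'}},\qquad a=\frac{1+\Sigma}2\,c,\qquad b=\frac{1-\Sigma}2\,c,$$

$$\mathcal K=\sum_{k\sigma}\omega_k(a_{k\sigma}^\dagger a_{k\sigma}+b_{k\sigma}b_{k\sigma}^\dagger)\ge0 .$$

By construction $\sum\omega_k(a^\dagger a-b^\dagger b)=H_0+V^\kappa$, so we only need $\sum\omega_k\{b,b^\dagger\}$. Explicitly,

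$$b_k=\frac12\Big(1-\frac{e_k}{\omega_k}\Big)c_k-\frac{J}{4\sqrt L}\sum_xe^{-ikx}(\vec\sigma\cdot\vec\tau_x)\varphi_{kx},\qquad \varphi_{kx}=\frac1{\sqrt L}\sum_{k'}\frac{\kappa_{kk'}e^{ik'x}}{\omega_k+\omega_{k'}}c_{k'} .$$

The first term contributes $\frac12\sum_k\omega_k(1-e_k/\omega_k)^2=\sum_k(R_k-m^2/2R_k)$. The cross terms vanish because ${\rm tr}\,\vec\sigma=0$. The second term contributes a spin interaction, together with a remainder from the on-site spin commutators. We obtain the exact identity

$$H_0+V^\kappa=\mathcal K-\sum_kR_k-m^2\Big[\sum_q\chi(q)\mathcal S(q)-L\chi(\pi)\Big]+\mathcal C, \tag{15}$$

where

$$\chi(q)=\frac1L\sum_k\frac{\kappa_{k,k+q}}{\omega_k+\omega_{k+q}},\qquad \mathcal S(q)=\frac1L\sum_{x,y}e^{iq(x-y)}\,\vec\tau_x\cdot\vec\tau_y\ge0,$$

$$\mathcal C=\frac{4m^2}{L}\sum_{k,x}\omega_k\,\vec\tau_x\cdot\varphi_{kx}^\dagger\vec\sigma\varphi_{kx}.$$

Note that $\sum_q\mathcal S(q)=3L$, $\chi\le C\lambda$ and $\|\varphi_{kx}\|^2\le C/\omega_k$. In particular $\|\mathcal C\|\le Cm^2L$.

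A rough use of (15) controls the electrons. Let $T=H_0+\sum_k|e_k|\ge0$, and let $N_{\rm ex}$ count particles and holes relative to the free Fermi sea. Then $|Q|\le N_{\rm ex}\le CyL+T/y$ for every $y>0$. Equation (15), with $\kappa\equiv1$ and coupling $2J$, gives $T+2V\ge-Cm^2\lambda L$. Comparison with the Fermi sea gives $\langle T+V-\mu Q\rangle\le0$. Taking first $y=4m$ and then $y=m\lambda^{1/2}$, we find

$$\langle T\rangle\le Cm^2\lambda L,\qquad\langle N_{\rm ex}\rangle\le Cm\lambda^{1/2}L. \tag{16}$$

Now put $\Lambda=m\lambda^2$. Set $\kappa_{kk'}=0$ exactly when $e_ke_{k'}>0$ and $\max(|e_k|,|e_{k'}|)>\Lambda$. The discarded terms scatter particles into particles or holes into holes, and at least one of the two modes has energy above $\Lambda$. Normal ordering them produces no contraction, since ${\rm tr}\,\vec\sigma=0$. The Schwarz inequality in position space therefore gives

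$$|\langle V-V^\kappa\rangle|\le Cm\big(\langle N_{\rm ex}\rangle\langle T\rangle/\Lambda\big)^{1/2}\le Cm^2\lambda^{-1/4}L .$$

Likewise, every normal-ordered term of $\mathcal C$ has a factor that removes a particle or a hole from $\psi$, in the bra or in the ket. The squared norms of these vectors, summed over $x$, are at most $\langle N_{\rm ex}\rangle/\omega_k^2$. Hence

$$|\langle\mathcal C\rangle|\le\frac{Cm^2}{L}\sum_k\omega_k^{-1/2}\big(L\langle N_{\rm ex}\rangle\big)^{1/2}=o(m^2)L. \tag{17}$$

The square $\mathcal K$ pays for the charge. We have $\mathcal K\ge2\mu\mathcal N$, with $\mathcal N=\sum(a^\dagger a+bb^\dagger)$. Measure the local moments in coherent states [19], with the positive operator measure $\prod_x(1+\vec\Omega_x\cdot\vec\tau_x)\,d\Omega_x/4\pi$. Let $G$, with $0\le G\le1$, be the one-electron density matrix conditional on the outcome.

Replacing $\vec\tau_x$ by $3\vec\Omega_x$ and averaging reproduces every term of $\langle\mathcal N\rangle$, except those with two spin operators on one site. Before or after the replacement, these terms have total norm at most $Cm^2L^{-1}\sum_{k,x}\|\varphi_{kx}\|^2\le Cm^2\lambda L$. Up to this error, $\langle\mathcal N\rangle$ is thus the average of

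$$\tfrac14{\rm Tr}\,[G(1+\Sigma)^2+(1-G)(1-\Sigma)^2],$$

where $\Sigma$ is now a numerical Hermitian matrix of size $2L$.

The antiunitary map $\phi(k)\mapsto\sigma^y\overline{\phi(-k)}$ changes the sign of $\Sigma$, whatever the spin configuration. The eigenvalues therefore form $L$ pairs $\pm s$. Let $G_\pm$ be the corresponding diagonal elements of $G$, and put $y=G_+-G_-$. A pair contributes

$$\tfrac12(1+s^2)+sy\ \ge\ \tfrac12(1-y^2)\ \ge\ \tfrac12(1-|y|)\ \ge\ \tfrac12(G_++G_--1).$$

Summing over pairs and averaging, we get

$$\langle\mathcal K\rangle\ge\mu\langle Q\rangle-Cm^3\lambda L. \tag{18}$$

We turn to the spin term of (15). Let $\rho=L^{-1}\sum_q\langle\mathcal S(q)\rangle\delta_q$. This is a positive measure of mass 3, with Fourier coefficients $\hat\rho(n)=\langle\vec\tau_0\cdot\vec\tau_n\rangle$. We claim that

$$\int\chi\,d\rho-\chi(\pi)\le4I+o(1),\qquad I=\iint_{e_k>0>e_{k'}}\frac{dk\,dk'}{(2\pi)^2(e_k-e_{k'})}<\infty. \tag{19}$$

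First, $\chi_{\max}\le\chi(\pi)+o(1)$. To see this, apply $(A+B)^2/(AR+BR')\le A/R+B/R'$ with $A=\alpha_k$, $B=1-\alpha_{k+p}$, $R=R_k$ and $R'=R_{k+p}$. It gives $\chi(\pi+p)\le(1+C|p|)\chi(\pi)$ for small $p$, which suffices when $|p|\le\lambda^{-2}$. For $|q|\le\lambda^{-2}$, pairs on opposite sides of the Fermi level contribute at most $C$, and the other retained pairs at most $C\ln(\Lambda/m)$. For all $q$, the bound $\omega_k+\omega_{k+q}\ge c(|\sin k|+|\sin q|)$ gives

$$\chi(q)\le C\ln(2/|\sin q|). \tag{20}$$

Thus $\chi\le C\ln\lambda$ outside $|q-\pi|\le\lambda^{-2}$, whereas $\chi(\pi)\ge c\lambda$.

Second, the length of the spins limits the weight of $\rho$ near $0$ and $\pi$. Since $\hat\rho(n)\le1$ for $0<n<L$, the kernel $|n^{-1}\sum_{j=1}^ne^{2ijq}|^2$ has $\rho$-integral at most $1+2/n$ when $2n\le L$. The kernel is at least $1-2n^2\sin^2q$. Taking $n=\lceil(y+m)^{-2/3}\rceil$ gives

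$$\rho(|\sin q|\le y)\le1+C(y+m)^{2/3}.$$

By (20), $\rho(\chi>s)\le1+Ce^{-cs}+Cm^{2/3}$. Integrating over the levels between a fixed $s$ and $\chi_{\max}$, we obtain

$$\int\chi\,d\rho-\chi_{\max}\le\int\min(\chi,s)\,d\rho-s+Ce^{-cs}+o(1).$$

Along any sequence $J\to0$, pass to a weak limit $\rho_\infty$. Away from $0$ and $\pi$, $\chi$ converges locally uniformly to

$$\chi_0(q)=\int_{e_ke_{k+q}<0}\frac{dk}{2\pi(|e_k|+|e_{k+q}|)},$$

whose mean over $q$ is $2I$. Set $\chi_0=\infty$ at $0$ and $\pi$. The upper limit of the left side of (19) is then at most $\int\min(\chi_0,s)\,d\rho_\infty-s+Ce^{-cs}$, for every $s$. The weight $w=\rho_\infty(\{0,\pi\})$ is at most 1. If $w<1$, this bound tends to $-\infty$ as $s\to\infty$.

If $w=1$, the Cesàro mean of $\hat\rho_\infty(2j)$ is 1. Let $P_{xy}$ exchange two local moments, and put $D(n)=\lim\|(1-P_{0n})\psi\|=[1-\hat\rho_\infty(n)]^{1/2}$. The identity $P_{02}=P_{0n}P_{2n}P_{0n}$ gives $D(2)\le2D(n)+D(n-2)$, and averaging over even $n$ gives $D(2)=0$. Hence $\hat\rho_\infty(2)=1$, and $\hat\rho_\infty(n)=\hat\rho_\infty(n-2)$ for $n\neq0,2$. So $\rho_\infty$ is $2\,dq/2\pi$ plus atoms of total weight 1 at $0$ and $\pi$. The bound then tends to $4I$, which proves (19).

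Collecting these estimates, and using that $E(\mu)$ is even and concave, we have

$$E_g\ge E(\mu)\ge-\sum_kR_k-(4I+o(1))m^2L. \tag{21}$$

A matching upper bound follows from a Schrieffer–Wolff trial state [20]. Let the local moments point along

$$\hat n_x=\big(\cos[(\pi+p)x],\ \sin[(\pi+p)x],\ 0\big),\qquad p\in2\pi\mathbb Z/L .$$

Split $V=V_\parallel+V_\perp$, where $V_\parallel$ retains $(\vec\sigma\cdot\hat n_x)(\vec\tau_x\cdot\hat n_x)$. For $0\le\mu'\le m$, let $\psi_0$ be this spin state times a Slater determinant that minimizes $H_0+V_\parallel-\mu'Q$. It is an eigenstate of that operator, with an eigenvalue that we call $E_{\rm cl}(\mu',p)$.

Fix a real smooth $\zeta(k,k')$ with compact support in $e_k>0>e_{k'}$, and put

$$A=\sum_{kk'}\zeta(k,k')\,c_k^\dagger V^\perp_{kk'}c_{k'}-{\rm h.c.}$$

The Fourier coefficients of $\zeta$ are absolutely summable, so nested commutators of fixed order have norm $O(L)$, with a factor $m$ for each $A$ or $V$. The energy of $e^{-A}\psi_0$ is therefore

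$$E_{\rm cl}(\mu',p)+\big\langle[A,V_\perp]+\tfrac12[A,[A,H_0]]\big\rangle_{\psi_0}+O_\zeta(m^3L).$$

In $\psi_0$ we have $\langle T\rangle\le CmL$. The squared Hilbert–Schmidt distance of its one-electron projection from the Fermi projection is thus $\langle N_{\rm ex}\rangle=o(L)$. By Wick's theorem, we may evaluate the middle term in the free Fermi sea, with error $o(m^2)L$.

In that state each pair $(k,k')$ has squared matrix element $4m^2/L$, summed over spins. The middle term is then

$$4m^2L\Big\{\iint[\zeta^2(e_k-e_{k'})-2\zeta]\frac{dk\,dk'}{(2\pi)^2}+o(1)\Big\}.$$

We let $J\to0$ and afterwards let $\zeta$ increase to $1/(e_k-e_{k'})$. The result is

$$E(\mu')\le E_{\rm cl}(\mu',p)-(4I-o(1))m^2L. \tag{22}$$

For the Néel state, filling the lower band gives $E_{\rm cl}(0,0)\le-\sum_kR_k$. Equations (21) and (22) then yield $E(\mu)\ge E_g-o(m^2)L$. This is (4) with $\epsilon/\mu^2\to0$. From (5) and (14) we conclude that *for every band (2), every sufficiently small $J\ne0$, every even $L\ge1/|J|$ and every $N$,*

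$$E_N-E_L\ \ge\ (1-o(1))\,\frac{\alpha|J|}{4}\,|N-L|. \tag{23}$$

The half-filled chain is thus an insulator at arbitrarily weak coupling.

The same estimates test the staggered-field approximation. The spiral couples $(k,\uparrow)$ to $(k+\pi+p,\downarrow)$ with strength $m$. Take $p=O(m)$ and let $L\to\infty$. To leading order the two branches cross at the energies $\pm e_*$, where $e_*=pv_0v_\pi/(v_0+v_\pi)$. Each crossing has density of states $\mathcal D=(v_0^{-1}+v_\pi^{-1})/2\pi$.

Without the coupling, filling the lower band costs $\mathcal De_*^2+o(m^2)$ per site relative to the Fermi sea. The coupling lowers this by the mean of $\sqrt{d^2+m^2}-d$, where $d=|e_k-e_{k+\pi+p}|/2$. The two zeros of $d$ are simple. Hence $d$ agrees with $d_k$ up to a factor $1+O(p)$, after a change of variable with Jacobian $1+O(p)$. This gain therefore differs from its value at $p=0$ by $O(|p|m^2\lambda)=o(m^2)$.

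Measured from a crossing, the energies obey $(E+v_0k)(E-v_\pi k)=m^2$ to leading order. The upper band then has $\mathcal D\sqrt{E^2-m_*^2}$ states per site below $E$, where $m_*=2m\sqrt{\alpha(1-\alpha)}$. In particular, the Néel mean-field gap is asymptotically $2m_*$. Filling the upper band up to $\mu'$ near the lower crossing, we obtain from (21) and (22)

$$\limsup_{L\to\infty}\frac{E(\mu')-E_g}{L}\le\mathcal D\Big[e_*^2-\int_{m_*}^{\mu'+e_*}\sqrt{E^2-m_*^2}\,dE\Big]+o(m^2). \tag{24}$$

For $\mu'=9m_*/10$ and $e_*=13m_*/30$, the bracket equals

$$m_*^2\Big[\frac{169}{900}-\frac{2\sqrt7}{9}+\frac12\ln\frac{4+\sqrt7}{3}\Big]<-0.002\,m_*^2 .$$

The ground state has therefore left half filling at this chemical potential. Together with (23), this shows that for small $J$

$$(1-o(1))\,\frac\alpha2\,|J|\ \le\ \Delta\ \le\ \frac9{10}\sqrt{\alpha(1-\alpha)}\;|J|. \tag{25}$$

For the chiral bands (3), the two coefficients are $(1-\xi)/4$ and $0.45\sqrt{1-\xi^2}$. For the nearest-neighbor chain they are $0.25$ and $0.45$. The thermodynamic gap of that chain thus lies strictly below the value $J/2$, which is both the mean-field result and the estimate of Ref. [3] for the pair-addition gap.

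Finally, consider the undamped band $e_k=-tk$, $|k|<\pi$. Here $\sum n^2|t_n|$ diverges, so the derivation of (6) and (7) fails. The linear law itself also fails, as we now show. Let $p=2\pi j/L<\pi$, and let $\mathcal W$ consist of the $j$ momenta above $\pi-p$, at the bottom of the band. Split the pair operator as

$$\sum_kc_{-p-k,\downarrow}c_{k\uparrow}=A+B,$$

where $B$ contains the terms with $k\in\mathcal W$. The map $k\mapsto-p-k$ preserves $\mathcal W$ modulo $2\pi$, and $[H_0,A^\dagger]=tpA^\dagger$. The sum $A+B$ commutes with $V$, and $B$ commutes with the part $V_{\mathcal W}$ of $V$ that acts within $\mathcal W$. Hence

$$[A,[V,A^\dagger]]=[[B,V],B^\dagger]=-X,\qquad X=\sum_{k\in\mathcal W,\,k'\notin\mathcal W}c_k^\dagger V_{kk'}c_{k'} .$$

Take a ground state of $H-\mu Q$, now with any $\mu\ge0$, and let $n_h$ be its mean number of holes in $\mathcal W$. Positivity of $\langle[A,[H-\mu Q,A^\dagger]]\rangle$ gives

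$$(2\mu-tp)\,(j-n_h-\langle Q\rangle)\le|\langle X\rangle|. \tag{26}$$

The operators $O_{k\sigma}=[c_{k\sigma},V]$ satisfy

$$\sum_\sigma\{O_{k\sigma},O_{k\sigma}^\dagger\}=\frac{m^2}L\sum_x\big[6-4c_x^\dagger(\vec\sigma\cdot\vec\tau_x)c_x\big]\le18m^2 .$$

Summing $\langle c_{k\sigma}[H-\mu Q,c^\dagger_{k\sigma}]\rangle\ge0$ over $\mathcal W$ therefore gives $t(\pi-p)n_h\le(18m^2jn_h)^{1/2}$. Since $X=-\sum_{k\in\mathcal W,\sigma}O_{k\sigma}c_{k\sigma}^\dagger-V_{\mathcal W}$, we also have $|\langle X\rangle|\le(18m^2jn_h)^{1/2}+3mn_h$. For $\mu<\Delta/2$, divide (26) by $j$, let $L\to\infty$, and then let $p\to0$. The result is

$$\Delta\le\frac{9J^2}{8\pi t}\,\big[1+O(|J|/t)\big]\qquad(e_k=-tk). \tag{27}$$

The exact gap of the undamped model thus cannot exceed the order $J^2/t$ found in Ref. [10].

To summarize, arbitrarily weak exchange of either sign makes the half-filled quantum Kondo chain an insulator, for the nearest-neighbor band and for the chiral band with any exponential cutoff. The gap is of order $|J|$, and the staggered-field approximation overestimates it even as $J\to0$. The range of $J$ covered depends on the cutoff, because the proof uses scattering onto the return branch. Positivity of the gap without a cutoff remains open, as do intermediate couplings and nonzero magnetic field.
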